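\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Weyl}{Weyl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pf}{pf}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathsf D}

\title{The Weyl principle and the odd plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
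A family of valuations satisfies Weyl's principle if it commutes with restriction to submanifolds. Such families are known on Riemannian, contact, pseudo-Riemannian and K\"ahler manifolds, each by a separate construction. We find all smooth families on Riemannian manifolds carrying any prescribed list of covariant tensor fields and closed forms. They form an algebra isomorphic to the algebra of reparametrization invariants of the same structure on the odd plane $\R^{0|2}$, where the space of all fields is finite-dimensional. The main tool is a way to evaluate a valuation on a map $\R^{0|2}\to M$, under which the Alesker product becomes the pointwise product. A tensor field contributes to Weyl's principle exactly when its Young diagram has at most two columns, and Finsler manifolds carry only the Euler characteristic. We answer two questions of Bernig, Fu, Solanes and Wannerer on the hermitian intrinsic volumes, extend Weyl's tube theorem to all real submanifolds of complex space forms, and express Faifman's contact valuations through the powers of a single invariant.
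\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Weyl \cite{We} proved that the volume of a thin tube around a submanifold of Euclidean space is determined by the induced metric. In Alesker's theory of valuations on manifolds \cite{A1,A2,AF,A5}, this says that every Riemannian manifold has an algebra of valuations, the intrinsic volumes, which commute with isometric embeddings. Fu and Wannerer \cite{FuW} showed that there are no other Riemannian valuations with this property, which is now called Weyl's principle.

Faifman \cite{Fa} found the same phenomenon in a geometry without a metric. He attached to a contact manifold of dimension $2n+1$ generalized valuations $\phi_0,\phi_2,\dots,\phi_{2n}$ that commute with contact embeddings, and extended them to dual Heisenberg manifolds. It is then natural to ask which geometric structures have a Weyl principle, and what the valuations are.

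This question has been studied one structure at a time. Bernig, Faifman and Solanes \cite{BFS1,BFS2} constructed and characterized the pseudo-Riemannian intrinsic volumes. Faifman and Wannerer \cite{FW1} showed that the Holmes--Thompson intrinsic volumes do not extend to Finsler manifolds. Bernig, Fu, Solanes and Wannerer \cite{BFSW} extended the hermitian intrinsic volumes of $\C^n$ to all K\"ahler manifolds. In \cite[Section 8]{BFSW} they ask whether these are the only K\"ahler valuations satisfying Weyl's principle, whether the principle extends to a class containing the submanifolds of K\"ahler manifolds, and whether other $G$-structures carry canonical algebras of valuations.

Our aim is to solve the problem for smooth valuations, at once for all structures that consist of a Riemannian metric and tensor fields.

\subsection{Informal summary}

A valuation can be evaluated on submanifolds of every dimension. We show that it can also be evaluated on a map from the odd plane $\Sigma=\R^{0|2}$, the supermanifold with two anticommuting coordinates. The value does not depend on the parametrization. It is multiplicative, like the value on a point. Unlike the values on points, these values determine the valuation up to a smooth measure.

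Weyl's principle suggests that the value of a canonical valuation on a map from $\Sigma$ should depend only on the structure induced on $\Sigma$. We prove this, and we prove that every invariant of the induced structure occurs. The tensor fields of a given type on $\Sigma$ form a finite-dimensional space, so the problem becomes one of finite-dimensional invariant theory.

Two earlier ideas are used. The functions on the space of maps $\Sigma\to M$, the action of reparametrizations on them, and the pull-back of tensors to $\Sigma$ were studied by Kochan and \v Severa \cite{KS}, without reference to valuations. For translation-invariant valuations, Faifman and Wannerer \cite{FW2} applied the Fourier transform to the defining current and showed that this yields the Alesker--Fourier transform; Berndtsson \cite{Be} has a related description by superforms. Our evaluation map is this Fourier transform, taken in each cotangent space. What makes it work on manifolds is that the result obeys the transformation law of \cite{KS}.

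\subsection{Main results}

The smooth valuations on $M^n$ form an algebra $\cV^\infty(M)$, whose unit is the Euler characteristic $\chi$. It is filtered by ideals $\cV^\infty(M)=\cW_0\supset\dots\supset\cW_n\supset\cW_{n+1}=0$, and $\cW_n$ is the space of smooth measures. Details on this and on the odd plane are in sections \ref{sec:prelim} and \ref{sec:valuations}.

A \emph{type} $\cT$ is a finite list of entries of two kinds: covariant $p$-tensors fixed by a given idempotent of the group algebra $\R[\mathfrak S_p]$, with $p\ge0$, and closed $p$-forms, with $p\geq1$. A \emph{structure} $\sigma=(g,T)$ of type $\cT$ is a Riemannian metric $g$ together with one field for each entry. No relation between $g$ and $T$ is required. Almost hermitian, contact metric, Sasakian, hyperk\"ahler and $G_2$ manifolds carry such structures, and so do all their submanifolds.

\begin{Definition}
A Weyl functor of type $\cT$ assigns to every manifold $M$, of any dimension, and every structure $\sigma$ on it a valuation $\phi^{M,\sigma}\in\cV^\infty(M)$, so that $e^*\phi^{M,\sigma}=\phi^{M',e^*\sigma}$ for all embeddings $e:M'\to M$. The algebra of Weyl functors is denoted $\Weyl(\cT)$.
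\end{Definition}

We assume neither continuity in $\sigma$ nor dependence on a finite jet.

Let $\theta^1,\theta^2$ be the coordinates on $\Sigma$. Let $W$ be the super vector space of fields $T$ on $\Sigma$, and $V$ that of pairs consisting of a symmetric $2$-tensor and such fields. The structures on $\R$, pulled back by $\theta^1\theta^2:\Sigma\to\R$, fill an open half-space $B$ of a linear subspace of $V$. Let $\cR$ be the algebra of functions on $V$ that are smooth along $B$ and formal power series in the transversal directions.

\begin{Theorem}\label{main:classification}
For every type $\cT$, the algebra $\Weyl(\cT)$ is isomorphic to the subalgebra of $\cR$ consisting of the functions invariant under reparametrizations of $\Sigma$.
\end{Theorem}

To describe the isomorphism, write a map $\Sigma\to M$ in a chart as
\[\Phi=x+\theta^1\psi_1+\theta^2\psi_2+\theta^1\theta^2y.\]
Let $\cA(M)$ be the algebra of reparametrization-invariant functions of $\Phi$, defined for $y\ne0$. Let $\cA_k(M)$ be the ideal of those of order at least $2k$ in $\psi$.

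\begin{Theorem}\label{main:transform}
For every manifold $M^n$ there is a homomorphism of algebras $\cV^\infty(M)\to\cA(M)$, $\phi\mapsto\widehat\phi$, which commutes with immersions. Its kernel is $\cW_n$, and for $n\geq1$ it induces an isomorphism
\[\cV^\infty(M)/\cW_{n-1}\simeq\cA(M)/\cA_{n-1}(M).\]
\end{Theorem}

In Theorem \ref{main:classification}, a functor $\phi$ corresponds to the invariant $F$ for which
\begin{equation}\label{eq:rule}
\widehat{\phi^{M,\sigma}}(\Phi)=F(\Phi^*\sigma).
\end{equation}
For the empty type the invariants are the power series in one variable $t$, a multiple of the first intrinsic volume. This recovers the Riemannian theory. In general the functors can be counted using the linear action of $\SL_2$ on $\Sigma$.

\begin{Theorem}\label{main:rank}
The Weyl functors that are positively homogeneous of degree $d\in\mathbb N$ in $T$ form a free $\C[[t]]$-module. Its rank is the number of odd-dimensional irreducible $\SL_2$-summands of the supersymmetric power $\Sym^dW^*$, minus the number of even-dimensional ones.

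A tensor field of a given Young symmetry admits a Weyl functor depending non-trivially on it if and only if its diagram has at most two columns.
\end{Theorem}

The next theorem answers the first two of the questions quoted above, which are numbers (2) and (3) in \cite[Section 8]{BFSW}.

\begin{Theorem}\label{main:kahler}
The Weyl functors of Riemannian manifolds with a closed $2$-form make up a power series algebra $\C[[t,s]]$. Every family of smooth valuations on K\"ahler manifolds that commutes with holomorphic isometric embeddings is determined by its values on the spaces $\C^n$, and it extends to a unique element of $\C[[t,s]]$.
\end{Theorem}

Thus the hermitian intrinsic volumes are characterized by Weyl's principle, and they need no complex structure. The $2$-form may be degenerate and unrelated to the metric.

\begin{Corollary}\label{main:tubes}
In a given complex space form, the volume of a tube of small radius $r$ around any compact real submanifold depends only on $r$, the induced metric and the restriction of the K\"ahler form.
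\end{Corollary}

The method also applies to two geometries outside Theorem \ref{main:classification}. The first statement strengthens the negative result of \cite{FW1}.

\begin{Theorem}\label{main:finsler}
A family of smooth valuations on Finsler manifolds that commutes with isometric embeddings is a multiple of $\chi$.
\end{Theorem}

If $\alpha$ is a contact form and $\alpha(y)\neq0$, then $\Phi^*\alpha$ has exactly one zero on $\Sigma$. Let $m$ be the $2\times2$ matrix of its derivatives there, and put $q=\det(m+m^T)/\det m$.

\begin{Theorem}\label{main:contact}
On a connected contact manifold $M^{2n+1}$, the finite parts of $1,q,\dots,q^n$ are the transforms of a basis of the span of $\phi_0,\phi_2,\dots,\phi_{2n}$.
\end{Theorem}

Theorem \ref{main:contact} relies on the uniqueness theorem of \cite{Fa}. We do not classify families of generalized valuations here.

\subsection{Plan of the paper}
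Sections \ref{sec:prelim} and \ref{sec:valuations} collect what we need about the odd plane and about valuations. Theorem \ref{main:transform} is proved in section \ref{sec:transform}, and Theorem \ref{main:classification} in section \ref{sec:classification}. Section \ref{sec:invariants} computes the invariants and contains the proofs of Theorems \ref{main:rank} and \ref{main:kahler} and of Corollary \ref{main:tubes}. Finsler and contact manifolds are treated in sections \ref{sec:finsler} and \ref{sec:contact}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Valuations and functions of $\Phi$ are complex-valued, while tensor fields are real. We write $\Lambda$ for a finitely generated real Grassmann algebra, which may be enlarged at any time. The \emph{body} of an element is its constant term. Smooth functions are evaluated on even elements by Taylor expansion at the body. Odd derivatives act from the left.

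Let $\psi_1,\psi_2$ be two $n$-tuples of odd variables. For a matrix $H$ put $[H]=\sum H_{ab}\psi_1^a\psi_2^b$, and normalize the Berezin integral by $\int e^{[H]}d\psi=\det H$. The group $\SL_2$ acts on the lower index of $\psi$. Its invariant polynomials form an algebra $\sD=\bigoplus_{k=0}^n\sD_k$, where $\sD_k$ has bidegree $(k,k)$.

\begin{Lemma}\label{lem:pairing}
If $S\in\sD$ and $\int Se^{[H]}d\psi=0$ for all $H$ in a non-empty open set of symmetric matrices, then $S=0$.
\end{Lemma}
\proof
The identity is polynomial, so it holds for all symmetric $H$. By the first fundamental theorem for $\SL_2$, the elements $[H]$ generate $\sD$, and hence the $e^{[H]}$ span it. The Berezin pairing is perfect and $\SL_2$-invariant, so it remains perfect on $\sD$.
\endproof

\begin{Lemma}\label{lem:symplectic}
If $\omega$ is a symplectic form on $\R^{2n}$, then $\det(\omega(\psi_i,\psi_j))^n\neq0$.
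\end{Lemma}
\proof
For a symmetric $2\times2$ matrix $c$ we have, in a symplectic basis,
\[\textstyle\int\exp\big(\sum c_{ij}\omega(\psi_i,\psi_j)\big)d\psi=(-4\det c)^n.\]
This is immediate for $n=1$, and both sides are multiplicative. The operator $\partial_{c_{11}}\partial_{c_{22}}-\frac14\partial_{c_{12}}^2$ takes $(\det c)^k$ to $k(k+\frac12)(\det c)^{k-1}$. Apply it $n$ times.
\endproof

\subsection{Maps from the odd plane}
Let $A$ be the exterior algebra on $\theta^1,\theta^2$, and $\partial_i=\partial/\partial\theta^i$. In a map $\Phi=x+\theta^1\psi_1+\theta^2\psi_2+\theta^1\theta^2y$, the entries of $x,y$ are even elements of $\Lambda$ and those of $\psi_i$ are odd. If $e$ is a smooth map, Taylor's formula shows that $e\circ\Phi$ has the coordinates
\begin{equation}\label{eq:chain}
e(x),\qquad de(\psi_1),\qquad de(\psi_2),\qquad de(y)-[D^2e].
\end{equation}
For $U\subset\R^n$ open, let $\cO(U)$ consist of the polynomials in $\psi$ with coefficients smooth in $(x,y)\in U\times(\R^n\setminus0)$. By \eqref{eq:chain}, these algebras glue to an algebra $\cO(M)$, and immersions act by pull-back.

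A \emph{reparametrization} is an even $\Lambda$-algebra automorphism of $\Lambda\otimes A$ whose linear part has a body of positive determinant. For each $\Lambda$ these form a connected Lie group. A function is therefore invariant exactly when it is annihilated by the vector fields $\partial_i$, $\theta^j\partial_i$, $\theta^1\theta^2\partial_i$. On $\cO(U)$ they act, as in \cite{KS}, by
\[
d_1=\psi_1\cdot\partial_x-y\cdot\partial_{\psi_2},\quad d_2=\psi_2\cdot\partial_x+y\cdot\partial_{\psi_1},\quad \psi_i\cdot\partial_{\psi_j}+\delta_{ij}\,y\cdot\partial_y,\quad\psi_i\cdot\partial_y.
\]
Since $d_2$ is conjugate to $d_1$ under $\SL_2$, we have $G\in\cA(U)$ if and only if $G=\sum G_k$, with $G_k$ taking values in $\sD_k$ and homogeneous of degree $-k$ in $y$, and
\begin{equation}\label{eq:invariance}
\psi_1\cdot\partial_yG=\psi_2\cdot\partial_yG=0,\qquad d_1G=0.
\end{equation}

\subsection{Tensors on the odd plane}
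The module $\Omega$ of differentials of $A$ is free on the odd generators $d\theta^i$. A $p$-tensor on $\Sigma$ is an even element of $\Lambda\otimes\Omega^{\otimes p}$, the tensor power being taken over $A$. We normalize components so that $Z_0\,dZ_1\otimes\dots\otimes dZ_p$, for even $Z_j\in\Lambda\otimes A$, has the components $Z_0\,\partial_{i_1}Z_1\cdots\partial_{i_p}Z_p$. Taking $Z_j=a_j\circ\Phi$ defines the pull-back of $a_0\,da_1\otimes\dots\otimes da_p$.

The factors $\partial_iZ_j$ are odd. Hence forms have symmetric components, and a form is closed when the symmetrization of $\partial_{i_0}T_{i_1\dots i_p}$ vanishes. Closed forms of positive degree are exact, by Cartan's formula for the Euler field. Symmetric tensors have antisymmetric components. A metric thus pulls back to a single function
\[h=(\Phi^*g)_{12}=h_0+\theta^1h_1+\theta^2h_2+\theta^1\theta^2h_{12},\]
and symmetric $3$-tensors pull back to zero. More generally, the tensors of a Young symmetry vanish on $\Sigma$ exactly when the diagram has more than two columns \cite{KS}.

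Put $\Phi_0=\theta^1\theta^2:\Sigma\to\R$. The pull-back by $\Phi_0$ sees only the $1$-jets at $0$ of functions and the values at $0$ of the other fields, and $c\,dz^2$ gives $h=c\,\theta^1\theta^2$. So $B$ is the half-space $h_{12}>0$ in its linear span. We fix structures $\sigma_b$ on $\R$, linear in $b\in B$, with $\Phi_0^*\sigma_b=b$.

Choose homogeneous linear coordinates $v=(b,w)$ on $V$ such that $w=0$ on $B$. Then $\cR=C^\infty(B)[[w]]$. Its elements can be evaluated on even elements of $\Lambda\otimes V$ with body in $B$, and they are determined by these values. For $\psi=0$ the map $\Phi$ factors through $\Phi_0$, so the body of $\Phi^*\sigma$ lies in $B$ whenever $y\neq0$. Thus $F\mapsto F(\Phi^*\sigma)$ is a homomorphism $\cR\to\cO(M)$ which commutes with reparametrizations.

\section{Valuation theory}\label{sec:valuations}

\subsection{Smooth valuations}
On an open set $U\subset\R^n$, a smooth valuation has the form $\phi(X)=\int_X\eta+\int_{N^*X}\omega$. Here $\eta$ is an $n$-form on $U$, $\omega$ is an $(n-1)$-form on the cosphere bundle, and $N^*X$ is the outer conormal cycle. We write $(x,\xi)$ for the coordinates on $T^*U$, and call a form \emph{Legendrian} if its product with $\xi\cdot dx$ vanishes. The following facts will be used.

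\begin{enumerate}[(V1)]
\item $\cV^\infty$ is a sheaf of filtered algebras with continuous product, and immersions induce filtered homomorphisms. In a chart, smooth valuations are continuous on convex bodies in the Hausdorff metric \cite{A1,A2,AF,A5}.

\item The \emph{leading term} $\lim_{\lambda\to0}\lambda^{-k}\phi(x+\lambda\,\bullet)$ identifies $\cW_k/\cW_{k+1}$ with the smooth sections of the bundle $\Val_k^\infty(TM)$ of smooth translation-invariant $k$-homogeneous valuations. This is compatible with immersions \cite{A2,A5}.

\item One can choose $\omega$ with $d\omega$ Legendrian. Then the form $d\omega+\eta$ and the function $C(x)=\phi(\{x\})$ determine $\phi$ and are determined by it \cite{BB}. For $k\geq1$, we have $\phi\in\cW_k$ if and only if $C=0$ and every term of $d\omega+\eta$ contains at least $k$ factors $dx^a$ \cite[Lemma 3.7]{Fa}.

\item Let $K\subset\R^n$ be a convex body with smooth, positively curved boundary, and $\mu$ a smooth compactly supported measure. The valuations given on convex bodies by $\phi_{K,\mu}(X)=\mu(X+K)$ span a dense subspace of $\cV^\infty(\R^n)$, and by \cite{A1}
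\[(\phi_{K,\mu}\cdot\phi_{K',\mu'})(X)=(\mu\times\mu')\{(v,v'):X\cap(v-K)\cap(v'-K')\neq\emptyset\}.\]
\end{enumerate}

\subsection{The symbol}
Take $\omega$ as in (V3). Pulled back to $U\times(\R^n\setminus0)$, it has coefficients homogeneous in $\xi$ of degree at least $1-n$, so it is locally integrable on $U\times\R^n$. Let $\tau=d\omega+\eta$ in the sense of currents. By Stokes' theorem on $\{|\xi|>\epsilon\}$, this is the sum of the pointwise $d\omega+\eta$ and of $C(x)\delta(\xi)\,d\xi_1\wedge\dots\wedge d\xi_n$. The current $\tau$ is closed and Legendrian, and its contraction with $\xi\cdot\partial_\xi$ vanishes.

Define a linear isomorphism $\beta$ from the forms in $dx,d\xi$ to the polynomials in $\psi$ as follows. Substitute $\psi_1^a$ for $dx^a$ and $\partial/\partial\psi_2^a$ for $d\xi_a$, and apply the result to $\pm\psi_2^1\cdots\psi_2^n$. The sign is fixed by $\int\beta(dx^1\wedge\dots\wedge dx^n)d\psi=1$. Contraction with $\partial/\partial\xi_a$ then becomes multiplication by $\psi_2^a$. For an $n$-form $\gamma$ and symmetric $H$,
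\begin{equation}\label{eq:beta}
\gamma|_{d\xi=H\,dx}=\Big(\int\beta(\gamma)e^{[H]}d\psi\Big)\,dx^1\wedge\dots\wedge dx^n.
\end{equation}
Indeed, this holds for $\gamma=dx^1\wedge\dots\wedge dx^n$. For $\gamma=(d\xi_a-\sum_bH_{ab}dx^b)\wedge\gamma'$ both sides vanish, since the integrand is the $\psi_2^a$-derivative of $\beta(\gamma')e^{[H]}$. In particular $\beta(d\xi_1\wedge\dots\wedge d\xi_n)=1$.

We call $S=S_\phi=\beta(\tau)$ the \emph{symbol} of $\phi$. The three properties of $\tau$ read
\begin{equation}\label{eq:symbol}
(\psi_1\cdot\partial_x+\partial_{\psi_2}\cdot\partial_\xi)S=0,\qquad\xi(\psi_1)S=\xi(\psi_2)S=0.
\end{equation}
The first two imply $\psi_1\cdot\partial_{\psi_2}S=0$, so $S$ is a highest vector of weight zero, hence $\SL_2$-invariant. Thus $S=\sum S_k$, where $S_0=C\delta(\xi)$, and $S_k$ is $\sD_k$-valued, smooth for $\xi\neq0$ and homogeneous of degree $k-n$ in $\xi$.

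Put $\cE_S(x,\xi,H)=\int Se^{[H]}d\psi$ for $\xi\neq0$. Let $e$ be a diffeomorphism with differential $J$. Up to orientation, $\tau$ does not depend on coordinates. So \eqref{eq:beta} gives
\[\cE_{S_{e^*\phi}}(x,J^T\xi,J^THJ+\xi\cdot D^2e)=|\det J|\,\cE_{S_\phi}(e(x),\xi,H).\]
Since $\int G(J\psi)d\psi=(\det J)^2\int G\,d\psi$, Lemma \ref{lem:pairing} yields
\begin{equation}\label{eq:change}
S_{e^*\phi}(x,J^T\xi,\psi)=|\det J|^{-1}S_\phi(e(x),\xi,J\psi)\,e^{-[\xi\cdot D^2e]}.
\end{equation}
The term $C\delta(\xi)$ obeys the same rule.

A \emph{shell} is a set $\{a\le u\le b\}$, where $u$ is a smooth function with positive definite Hessian on a convex open subset of $U$, the set $\{u\le b\}$ is compact, and $\min u<a<b$. By Stokes' theorem and \eqref{eq:beta},
\begin{equation}\label{eq:shell}
\phi(\{u\le b\})-\phi(\{u\le a\})=\int_{a\le u\le b}\cE_S(x,du,D^2u)\,dx.
\end{equation}
Call $S'=\sum_{k\geq1}S'_k$ \emph{admissible} if each $S_k'$ is continuous for $\xi\ne0$, $\sD_k$-valued, homogeneous of degree $k-n$, and annihilated by $\xi(\psi_1)$ and $\xi(\psi_2)$. The anticommutator of $\xi(\psi_i)$ and $\xi\cdot\partial_{\psi_i}$ is $|\xi|^2$, so in this case
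\begin{equation}\label{eq:factor}
S'_k=\xi(\psi_1)\,\xi(\psi_2)\cdot O(|\xi|^{k-n-2}),
\end{equation}
locally uniformly in $x$.

\begin{Lemma}\label{lem:recognition}
If an admissible $S'$ satisfies \eqref{eq:shell} for all shells, then $S'=S_\phi$ for $\xi\neq0$.
\end{Lemma}
\proof
Put $\cE=\cE_{S'}-\cE_{S_\phi}$. By the coarea formula,
\[\int_{u=0}\cE(x,du,D^2u)\,|du|^{-1}=0\]
whenever $a<0<b$. By admissibility, $\cE(x,\lambda\xi,\lambda H+\xi\otimes\zeta+\zeta\otimes\xi)=\cE(x,\xi,H)$ for $\lambda>0$. So replacing $u$ by $u/(1+\epsilon f)$, with $f$ smooth and $\epsilon$ small, multiplies the integrand by $1+\epsilon f$. The integrand therefore vanishes pointwise. Now take for $u$ the quadratic functions with large Hessian and use Lemma \ref{lem:pairing}.
\endproof

\section{Evaluation on the odd plane}\label{sec:transform}

\subsection{Constructing the transform}
Let $\cF f(y)=\int f(\xi)e^{-i\xi\cdot y}d\xi$.

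\begin{Definition}
The transform of $\phi\in\cV^\infty(U)$ is the restriction to $y\ne0$ of
\[\widehat\phi=\sum_{k=0}^n(-i)^k\cF S_k.\]
\end{Definition}

Its $k$-th term is smooth for $y\neq0$ and homogeneous of degree $-k$. Under $\cF$, the operator $\xi$ becomes $i\partial_y$ and $\partial_\xi$ becomes $iy$. With the factors $(-i)^k$, equations \eqref{eq:symbol} become exactly \eqref{eq:invariance}. Hence $\widehat\phi\in\cA(U)$.

Likewise, multiplication by $e^{-[\xi\cdot D^2e]}$ becomes the shift $e^{-[D^2e]\cdot\partial_y}$, so \eqref{eq:change} becomes
\[\widehat{e^*\phi}(x,\psi,y)=\widehat\phi\big(e(x),J\psi,Jy-[D^2e]\big).\]
This is the rule \eqref{eq:chain}. We obtain a continuous linear map $\cV^\infty(M)\to\cA(M)$ on every manifold. Clearly $\widehat\chi=1$.

\subsection{Restriction}

\begin{Proposition}\label{prop:restriction}
The transform commutes with immersions.
\end{Proposition}
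\proof
It is enough to restrict to a coordinate hyperplane in $\R^n$, with $n\geq2$. Write $x=(x',z)$ and $\xi=(\xi',\zeta)$, and let $\bar S_k$ be $S_k$ with $\psi_1^n=\psi_2^n=0$. Then $\bar S_n=0$. By \eqref{eq:factor},
\begin{equation}\label{eq:decay}
|\bar S_k|\le c\,|\xi'|^2|\xi|^{k-n-2},\qquad1\le k\le n-1.
\end{equation}
So the integrals $S'_k(x',\xi')=\int\bar S_k(x',0,\xi',\zeta)\,d\zeta$ converge, and $S'=\sum S'_k$ is admissible on the hyperplane.

Take a shell $\{a\le u\le b\}$ in the hyperplane, and apply \eqref{eq:shell} to $u_\lambda=u(x')+\lambda z^2/2$. As $\lambda\to\infty$, the left side tends by (V1) to the corresponding difference for the restricted valuation. The integrand on the right is
\[\int Se^{[D^2u]}d\psi+\lambda\int\bar Se^{[D^2u]}d\psi',\]
evaluated at $\xi=(du,\lambda z)$. On the shells of $u_\lambda$, $|\xi|$ is bounded away from zero uniformly in $\lambda\geq1$. So the first summand is bounded, and its integral tends to zero with the volume of the shell. In the second we substitute $\zeta=\lambda z$. By \eqref{eq:decay} and dominated convergence, its integral tends to $\int_{a\le u\le b}\cE_{S'}\,dx'$. By Lemma \ref{lem:recognition}, the restricted valuation has the symbol $C\delta(\xi')+S'$.

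It remains to see that $\cF S_k'(y')=\cF\bar S_k(y',0)$ for $y'\neq0$. Insert $e^{-\epsilon\zeta^2}$ in the integral defining $S'_k$. The result converges to $S'_k$ as a tempered distribution when $\epsilon\to0$, by \eqref{eq:decay}. Its Fourier transform is the average of $\cF\bar S_k(y',y_n)$ against a Gaussian approximate identity in $y_n$.
\endproof

\subsection{The product}
We show that the symbol of a product is the convolution of the symbols. This is a version of the Alesker--Bernig formula \cite{AB}; we give a direct proof in our normalization.

\begin{Proposition}\label{prop:product}
$\widehat{\phi\cdot\phi'}=\widehat\phi\;\widehat{\phi'}$.
\end{Proposition}
\proof
By locality and (V4), we may take $\phi=\phi_{K,\mu}$ and $\phi'=\phi_{K',\mu'}$, with symbols $S$ and $S'$. We identify $\mu,\mu'$ with their densities, and write $h_K$ for the support function.

\textit{Step 1.} For an invertible symmetric matrix $P$ put $\Theta(P)=\det P\cdot e^{[P^{-1}]}\in\sD$. By Jacobi's formula for the minors of an inverse, $\Theta$ extends polynomially to all symmetric $P$, and its $\sD_k$-component has degree $n-k$. The identities
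\begin{gather*}
\psi_1\Theta(P)=-P\partial_{\psi_2}\Theta(P),\qquad\int\Theta(P)e^{[H]}d\psi=\det(I+PH),\\
\int\Theta(P)\Theta(P')e^{[H]}d\psi=\det(P+P'+P'HP)
\end{gather*}
are clear for invertible matrices, and hence always hold. For the same reason both determinants are non-negative when $P,P',H\geq0$.

\textit{Step 2.} The left side of \eqref{eq:shell} for $\phi$ is the measure of the set of $v$ for which the minimum of $u$ on $v-K$ lies in $(a,b]$. A point $x$ of the shell is the minimum point exactly when $v=x+\nabla h_K(du(x))$. This map has Jacobian $\det(I+P\,D^2u)$, where $P=D^2h_K(du)$. Since $D^2h_K(\xi)\,\xi=0$, Step 1 and Lemma \ref{lem:recognition} give
\[S=\mu(x+\nabla h_K(\xi))\,\Theta(D^2h_K(\xi))\qquad(\xi\neq0).\]

\textit{Step 3.} Let $k,l\geq1$ and $k+l\le n$. Since $\eta(\psi_i)S'_l(\eta)=0$, \eqref{eq:factor} shows that
\[S_k(\xi-\eta)S'_l(\eta)=O(|\xi|^2|\eta|^{k+l-2n-2})\quad\text{for }|\eta|\geq2|\xi|.\]
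Both factors are locally integrable, so
\begin{equation}\label{eq:conv}
\int|S_k(\xi-\eta)S_l'(\eta)|\,d\eta\le c\,|\xi|^{k+l-n}.
\end{equation}
For $k+l>n$ the product is zero. Thus the convolution $S*S'$ in $\xi$ is defined, and it is admissible away from $\xi=0$.

\textit{Step 4.} For almost all $(v,v')$ the boundaries of $v-K$ and $v'-K'$ are transversal. A point $x$ of the shell then minimizes $u$ on their intersection exactly when it lies in both bodies and $du(x)=\xi+\eta$, with $\xi,\eta$ in their inner normal cones at $x$. The triple $(x,\xi,\eta)$ is unique. We compute the left side of \eqref{eq:shell} for $\phi\cdot\phi'$ from (V4).

If $\eta=0$, then $v$ is as in Step 2 and $v'\in x+K'$ is arbitrary. This contributes $C'\cE_S$ to the integrand. Similarly, $\xi=0$ contributes $C\cE_{S'}$. The remaining pairs are parametrized by
\[(x,\xi)\mapsto\big(x+\nabla h_K(\xi),\ x+\nabla h_{K'}(du(x)-\xi)\big).\]
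The absolute value of the Jacobian is $\det(P+P'+P'\,D^2u\,P)$, where $P=D^2h_K(\xi)$ and $P'=D^2h_{K'}(\eta)$. By Steps 1 and 2, the three contributions add up to $\cE_{S*S'}$. Also $(\phi\cdot\phi')(\{x\})=C(x)C'(x)$. Lemma \ref{lem:recognition} gives $S_{\phi\cdot\phi'}=S*S'$.

\textit{Step 5.} Let $f$ be a smooth cut-off function equal to $1$ near $0$, and $f_R=f(\bullet/R)$. Then $\cF(S*f_RS')=\cF S\cdot\cF(f_RS')$. As $R\to\infty$, $S*f_RS'$ tends to $S*S'$ as a tempered distribution by \eqref{eq:conv}, while $\cF(f_RS')\to\cF S'$ locally uniformly on $y\neq0$.
\endproof

\subsection{Kernel and image}

\proof[Proof of Theorem \ref{main:transform}]
A homogeneous distribution of degree greater than $-n$ on $\R^n$ is determined by its restriction to the complement of the origin. So (V3) shows that, for $k\le n$, we have $\phi\in\cW_k$ if and only if $\widehat\phi\in\cA_k(M)$. The symbol of a smooth measure does not depend on $\xi$, so its transform vanishes for $y\neq0$. The kernel is therefore $\cW_n$.

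In view of Propositions \ref{prop:restriction} and \ref{prop:product}, it remains to find, for $k\le n-2$ and $G\in\cA_k(M)$, a valuation $\phi$ with $G-\widehat\phi\in\cA_{k+1}(M)$. If $k=0$, then $G_0$ is independent of $y$ by \eqref{eq:invariance}, and we take any $\phi$ with $C=G_0$.

Let $k\geq1$ and fix $x$. By \eqref{eq:chain}, $G_k(x,\bullet)$ is intrinsically defined on $T_xM$. It is annihilated by $\psi_i\cdot\partial_y$ and by $y\cdot\partial_{\psi_2}$. Since $k+1<n$, these equations persist across $y=0$. Hence $i^k\cF^{-1}G_k(x,\bullet)$ satisfies \eqref{eq:symbol}, with no dependence on the base point. It thus corresponds under $\beta$ to a translation-invariant closed Legendrian form $\tau^x$ on the cosphere bundle of $T_xM$, of bidegree $(k,n-k)$.

As a form on the sphere with values in $\wedge^kT_x^*M$, the form $\tau^x$ is exact. For $k\geq2$ this is because $H^{n-k}(S^{n-1})=0$. For $k=1$ its integral vanishes, as the current is closed across $\xi=0$. Hodge theory gives a primitive depending smoothly on $x$. This defines a smooth section of $\Val^\infty_k(TM)$ with the transforms $G_k(x,\bullet)$. By (V2), it is the leading term of some $\phi\in\cW_k$. By \eqref{eq:change} for dilations, the leading term of $\phi$ at $x$ has the symbol $S_k(x,\bullet)$. So $\widehat\phi_k=G_k$.
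\endproof

\section{The classification of Weyl functors}\label{sec:classification}

Fix a type. A \emph{natural function} $G$ assigns to each $(M,\sigma)$ an element $G^{M,\sigma}\in\cO(M)$, compatibly with embeddings. It need not be invariant under reparametrizations. Unless stated otherwise, $M\times\R^m$ carries the metric $g+\sum dz_i^2$ and the fields $T$ pulled back from $M$.

\subsection{The first variation}

\begin{Lemma}\label{lem:variation}
A natural function $G$ depends smoothly on $\sigma$ in every finite-dimensional affine family of structures. There are natural functions $G_j$, one for each coordinate $v^j$ on $V$, such that
\[L^{M,\sigma}(\dot\sigma):=\frac d{d\epsilon}\Big|_{0}G^{M,\sigma+\epsilon\dot\sigma}=\sum_jv^j(\Phi^*\dot\sigma)\,G_j^{M,\sigma}.\]
\end{Lemma}
\proof
All statements are local on $M$.

\textit{Step 0.} Given $\dot\sigma_1,\dots,\dot\sigma_m$, put the structure $\sigma+\sum z_i\dot\sigma_i+\sum dz_i^2$ on a neighborhood of $M$ in $M\times\R^m$. For the closed forms among the fields, write $\dot\sigma_i=d\gamma_i$ and use $d(z_i\gamma_i)$ in place of $z_i\dot\sigma_i$. The slice $M\times\{z\}$ inherits $\sigma+\sum z_i\dot\sigma_i$. By naturality, $G$ is smooth in $z$. In particular $L$ exists, is linear in $\dot\sigma$, is smooth along such families, and commutes with embeddings.

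By linearity we may vary one field at a time. Let $\pi$ be the idempotent of that field, which is the symmetrization for the metric, and put
\[\langle a_0,\dots,a_p\rangle=\pi(a_0\,da_1\otimes\dots\otimes da_p).\]
For a closed $(p+1)$-form, let $\pi$ be the antisymmetrization and apply $d$ to the right side. In both cases every variation is locally a finite sum of brackets.

\textit{Step 1.} Consider $Y=L^{M\times\R^{p+1}}\langle z_0,\dots,z_p\rangle$. It is a function of $\Phi$ and of even elements $Z_0,\dots,Z_p\in\Lambda\otimes A$. Define
\[\ell^M(\Phi;Z_0,\dots,Z_p)=\partial_{\epsilon_0}\cdots\partial_{\epsilon_p}\big|_0\,Y(\Phi,\epsilon_0Z_0,\dots,\epsilon_pZ_p).\]
This is multilinear in the coordinates of the $Z_i$, and its coefficients are natural functions. Restricting $Y$ to the graph of $(\epsilon_0a_0,\dots,\epsilon_pa_p):M\to\R^{p+1}$ gives
\[Y(\Phi,\epsilon_0\Phi^*a_0,\dots,\epsilon_p\Phi^*a_p)=\epsilon_0\cdots\epsilon_p\,L^{M,\,\sigma+\sum\epsilon_i^2da_i^2}\langle a_0,\dots,a_p\rangle(\Phi).\]
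Therefore
\begin{equation}\label{eq:ell}
L^{M,\sigma}\langle a_0,\dots,a_p\rangle(\Phi)=\ell^M(\Phi;\Phi^*a_0,\dots,\Phi^*a_p).
\end{equation}

\textit{Step 2.} The bracket satisfies the following relations:
\begin{enumerate}[(a)]
\item $\langle a_0,\dots,a'a'',\dots\rangle=\langle a_0a',\dots,a'',\dots\rangle+\langle a_0a'',\dots,a',\dots\rangle$;
\item it vanishes after $1-\pi$ is applied to the last $p$ arguments;
\item in the case of closed forms, $\langle1,a_1,\dots,a_p\rangle=0$.
\end{enumerate}
Each relation is multilinear in $l\le p+2$ functions. Take for these the last $l$ coordinates of $M\times\R^l$, and apply \eqref{eq:ell} on that manifold at $(\Phi,\epsilon Z_1,\dots,\epsilon Z_l)$. Divide by $\epsilon^l$ and let $\epsilon\to0$. By naturality of the coefficients, $\ell^M(\Phi;\bullet)$ satisfies the same relation for arbitrary even arguments in $\Lambda\otimes A$.

\textit{Step 3.} On $\Sigma$, the bracket maps $A^{\otimes(p+1)}$ onto the summand of $V$ under consideration. Its kernel is spanned by the relations (a)--(c) for homogeneous elements of $A$, read with the sign rule. Indeed, (a) is the standard presentation of $\Omega^{\otimes p}$, (b) passes to the image of $\pi$, and (c) divides by the kernel of $d$.

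For homogeneous $a_i\in A$, put $Z_i=c_ia_i$ in Step 2, where the $c_i\in\Lambda$ are monomials in disjoint sets of generators and have the parities of the $a_i$. This shows that $\ell^M$, as a linear function on $A^{\otimes(p+1)}$, vanishes on the kernel. Hence
\[\ell^M(\Phi;Z_0,\dots,Z_p)=\sum_jv^j\big(\langle Z_0,\dots,Z_p\rangle\big)\,G_j^{M,\sigma}(\Phi).\]
The $G_j$ are fixed linear combinations of the coefficients of $\ell^M$, so they are natural. Now use \eqref{eq:ell}.
\endproof

\subsection{Natural functions}

\begin{Proposition}\label{prop:natural}
Every natural function equals $F(\Phi^*\sigma)$ for a unique $F\in\cR$.
\end{Proposition}
\proof
\textit{Existence.} Iterating Lemma \ref{lem:variation}, we obtain natural functions $G_{j_1\dots j_k}=(G_{j_1\dots j_{k-1}})_{j_k}$. Put
\[F(b,w)=\sum_{k\geq0}\frac1{k!}\sum_{j_1,\dots,j_k}w^{j_1}\cdots w^{j_k}\,G_{j_1\dots j_k}^{\R,\sigma_b}(\Phi_0),\]
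where the indices run over the coordinates $w$ only. The coefficients are smooth in $b$, so $F\in\cR$.

It suffices to prove $G^{M,\sigma}(\Phi)=F(\Phi^*\sigma)$ when $x,y$ are real and the $2n$ entries of $\psi$ generate $\Lambda$. Both sides are limits, as $\epsilon\to0$, of their values at $(\Phi,\epsilon\Phi_0):\Sigma\to M\times\R$. For $\epsilon\neq0$, an affine change of coordinates brings this map to the form
\[\Psi=(\theta^1\psi_1+\theta^2\psi_2,\ \Phi_0).\]
We may therefore take $\Phi=\Psi$, with $\sigma$ a structure near the origin of $\R^n\times\R$.

For $b\in B$ and $r>0$, let $\sigma_{b,r}$ be $\sigma_b$ on the last factor, with $r^2\sum(dx^a)^2$ added to the metric. The segment from $\sigma_{b,r}$ to $\sigma$ consists of structures. Put $\Delta^j=v^j(\Psi^*\sigma-\Psi^*\sigma_{b,r})$. Taylor's formula along the segment and Lemma \ref{lem:variation} give
\[G^\sigma(\Psi)=\sum_{k\le2n}\frac1{k!}\sum\Delta^{j_1}\cdots\Delta^{j_k}\,G^{\sigma_{b,r}}_{j_1\dots j_k}(\Psi)+\sum\Delta^{j_0}\cdots\Delta^{j_{2n}}R_{j_0\dots j_{2n}}(b,r).\]
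Here the indices run over all coordinates on $V$, and the remainders are smooth in $b$.

This is an identity between smooth functions of $b$, so it also holds for $\Lambda$-valued $b$. Take for $b$ the $b$-coordinates of $\Psi^*\sigma$. Then all $\Delta^j$ have zero body, and the last sum vanishes. As $r\to0$, the vector $\Delta$ tends to $(0,w(\Psi^*\sigma))$. Moreover, for every natural function $G'$,
\[G'^{\,\sigma_{b,r}}(\Psi)=G'^{\,\sigma_{b,1}}(r\theta^1\psi_1+r\theta^2\psi_2,\Phi_0)\longrightarrow G'^{\,\R,\sigma_b}(\Phi_0),\]
together with all derivatives in $b$. In the limit we get $G^\sigma(\Psi)=F(\Psi^*\sigma)$.

\textit{Uniqueness.} Suppose that the series $F(b,\bullet)$ is non-zero for some $b\in B$, and let $k$ be its order. Set $w^j=c_{j1}+\dots+c_{jk}$, where the $c_{ji}$ are long monomials in disjoint sets of generators of $\Lambda$, of the same parity as $w^j$. Then $F(b,w)\neq0$. We show that $(b,w)$ has the form $\Phi^*\sigma$.

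The vector $(0,w)$ is a real linear combination of terms $c\,\langle a_0,\dots,a_p\rangle$, where $c$ is one of the $c_{ji}$ and the $a_i\in A$ are monomials. Factor $c=c_0\cdots c_p$ into non-constant monomials having the parities of the $a_i$. The term then equals $\pm\langle Z_0,\dots,Z_p\rangle$ with $Z_i=c_ia_i$. Note that $dZ_i\otimes dZ_i=0$, because $c_i^2=0$.

Introduce new coordinates $z_0,\dots,z_p$ for each term. Let $\sigma$ be $\sigma_b+\sum dz_i^2$ plus the corresponding combination of the brackets $\langle z_0,\dots,z_p\rangle$. This is a structure near the origin, since the brackets added to the metric vanish there. The map with components $\Phi_0$ and $Z_i$ pulls it back to $(b,w)$.
\endproof

\proof[Proof of Theorem \ref{main:classification}]
Let $\phi$ be a Weyl functor. By Theorem \ref{main:transform}, $\widehat\phi$ is a natural function, so \eqref{eq:rule} holds for a unique $F\in\cR$. If $X$ is a vector field on $\Sigma$, then $(XF)(\Phi^*\sigma)=X\widehat\phi=0$, and uniqueness gives $XF=0$. Thus $\phi\mapsto F$ is a homomorphism of algebras into the invariants. If $F=0$, then $\phi^{M\times\R}$ is a smooth measure, and its restriction $\phi^M$ vanishes.

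Conversely, let $F$ be invariant and $\dim M=n$. By Theorem \ref{main:transform}, there is a valuation on $M\times\R^2$ whose transform is $F(\Phi^*\sigma)$ modulo $\cA_{n+1}$, and it is unique modulo $\cW_{n+1}$. Let $\phi^{M,\sigma}$ be its restriction to $M$. This is well defined and satisfies \eqref{eq:rule}, since $\cW_{n+1}$ and $\cA_{n+1}$ vanish on $M$. If $M'\subset M$ is a submanifold, the valuation chosen on $M\times\R^2$ restricts to a valid choice on $M'\times\R^2$. So $\phi$ is a Weyl functor.
\endproof

\section{Computing the invariants}\label{sec:invariants}

\subsection{Normalizing the metric}
A reparametrization $\gamma$ acts by $h\mapsto(h\circ\gamma)\det(\partial_i\gamma^j)$. A unique affine map $\theta\mapsto\lambda\theta+\theta_0$, with $\lambda$ of positive body, brings $h$ to the form
\begin{equation}\label{eq:normal}
h=t+\theta^1\theta^2,\qquad t=\frac{h_0-h_1h_2/h_{12}}{\sqrt{h_{12}}}.
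\end{equation}
For example, in Euclidean space $t=[D^2|y|]$. The normal form is preserved by $\SL_2$ and by the odd vector fields
\[Q_i=(t+\theta^1\theta^2)\,\partial_i.\]
Indeed, let $\epsilon$ be odd and $\gamma=(\theta^1+\epsilon h,\theta^2)$. Then
\begin{equation}\label{eq:gamma}
\partial_1\gamma^1=1-\epsilon\theta^2,\qquad\partial_2\gamma^1=\epsilon\theta^1,
\end{equation}
and $h$ goes to $(h+\epsilon t\theta^2)(1-\epsilon\theta^2)=h$.

\begin{Proposition}\label{prop:slice}
$\Weyl(\cT)$ is isomorphic to the algebra of functions $F(t,T)$, $T\in W$, that are invariant under the action of $\SL_2$, $Q_1$ and $Q_2$ on $T$. Here $F$ is smooth in the $b$-coordinates of $T$, and a formal power series in $t$ and the other coordinates.
\end{Proposition}
\proof
After the normalization, $t$ and $T$ are polynomials in $h_{12}^{-1/4}$ and the original coordinates. So restriction to the slice \eqref{eq:normal} identifies the elements of $\cR$ invariant under the affine maps above with all functions $F(t,T)$. These maps normalize the Lie algebra of vector fields on $\Sigma$. Full invariance can therefore be tested at points of the slice. There the Lie algebra is spanned over $\Lambda$ by the translations, the dilation, $\mathfrak{sl}_2$ and the $Q_i$.
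\endproof

In particular $\Weyl(\cT)=\C[[t]]$ whenever $W=0$.

\proof[Proof of Theorem \ref{main:rank}]
A smooth homogeneous function on a vector space is a polynomial. So the functors of degree $d$ form the joint kernel of $\mathfrak{sl}_2,Q_1,Q_2$ on $\C[[t]]\otimes\Sym^dW^*$. This is a free module. The operators are polynomial in $t$, so its rank is the dimension of the kernel at a generic value of $t$. All values $t>0$ are equivalent under dilations of $\Sigma$, and we take $t=1$.

Then $Q_1^2=\theta^2\partial_1$, and the five vector fields span $\mathfrak{osp}(1|2)$. Its finite-dimensional modules are completely reducible \cite{DH}. Each non-trivial irreducible one is a sum of two irreducible $\SL_2$-modules of consecutive dimensions \cite{SNR}. So the stated difference counts the trivial summands.

If the diagram has more than two columns, then $W=0$. Otherwise $W^*$ has an irreducible summand. Since $-1\in\SL_2$ acts on $W$ as the parity, the even part of this summand has odd dimension $k$, and its odd part has even dimension $l=k\pm1$. By the Clebsch--Gordan rule, its supersymmetric square contributes
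\[\tfrac{k+1}2+\tfrac l2-\min(k,l)=1\]
to the rank. Hence there is a non-zero functor of degree $2$.
\endproof

\subsection{Closed two-forms and K\"ahler manifolds}

\proof[Proof of Theorem \ref{main:kahler}]
\textit{Step 1.} The closed $2$-forms on $\Sigma$ are given by
\[\omega_{11}=a+2\theta^2\rho_1,\qquad\omega_{12}=b-\theta^1\rho_1+\theta^2\rho_2,\qquad\omega_{22}=c-2\theta^1\rho_2,\]
with $a,b,c$ even and $\rho_1,\rho_2$ odd. All five coordinates are formal, since $\R$ has no $2$-forms. The $\SL_2$-invariant series are
\[F=F_0(t,\Delta)+F_1(t,\Delta)\rho_1\rho_2,\qquad\Delta=ac-b^2.\]
By \eqref{eq:gamma}, the reparametrization generated by $\epsilon Q_1$ changes $(a,b,c,\rho_1,\rho_2)$ by $\epsilon\,(0,-t\rho_1,-2t\rho_2,a,b)$. Hence
\[Q_1F=(F_1-2t\,\partial_\Delta F_0)(a\rho_2-b\rho_1).\]
As $Q_2$ is conjugate to $Q_1$, the invariants are exactly the series $F_0(t,s)$, where
\[s=ac-b^2+2t\rho_1\rho_2.\]

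\textit{Step 2.} Multiplying $(g,\omega)$ by $\lambda^2$ multiplies $t$ by $\lambda$ and $s$ by $\lambda^2$. So on $\C^n$ these functors give translation-invariant and $\mathrm U(n)$-invariant valuations of degrees $1$ and $2$. Let $n\geq3$. On $\R^n\subset\C^n$ we have $s=0$ and $t^2\neq0$. On $\C^n$ we have $s\neq0$ by Lemma \ref{lem:symplectic}, since its transform is $\det(\omega(\psi_i,\psi_j))$ when $|y|=1$ and $\psi_i\perp\C y$.

By Fu's theorem \cite{Fu}, $\varprojlim\Val^{\mathrm U(n)}$ is a power series algebra on two generators of degrees $1$ and $2$. It follows that evaluation on the spaces $\C^n$ is an isomorphism $\C[[t,s]]\to\varprojlim\Val^{\mathrm U(n)}$.

\textit{Step 3.} It remains to show that a family $\phi$ on K\"ahler manifolds, commuting with embeddings and vanishing on all $\C^n$, is zero. Suppose that $\phi^M\in\cW_k$ for all $M$. We prove that its leading term vanishes at every point; induction on $k$ then finishes the proof.

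Choose holomorphic coordinates and a potential $u=|z|^2+O(|z|^3)$ at the given point. Every cubic monomial in $z,\bar z$ is divisible by a holomorphic or antiholomorphic quadratic monomial. So
\[u=|z|^2+\sum_j\operatorname{Re}(a_jf_j),\]
with holomorphic quadratic monomials $a_j$ and smooth functions $f_j$. For large $R$, both
\[|z|^2+\sum_j\operatorname{Re}(\zeta_jf_j)+R|\zeta|^2\qquad\text{and}\qquad u+R|\zeta|^2\]
are K\"ahler potentials near the origin of the $(z,\zeta)$-space. The submanifolds $\zeta=0$ and $\zeta=a(z)$ are tangent at the origin, so by (V2) the leading terms of $\phi$ on them agree there. The first potential induces $|z|^2$ and $u+R|a|^2$ on these submanifolds, and the second induces $u$ and $u+R|a|^2$. Thus the leading term for $u$ equals that for $|z|^2$, which is zero.
\endproof

\proof[Proof of Corollary \ref{main:tubes}]
The tube volume is the value on the submanifold of an isometry-invariant smooth valuation, obtained by pulling back the volume form under the normal exponential map. By \cite{BFSW}, such a valuation is a linear combination of hermitian intrinsic volumes, and these commute with K\"ahler embeddings. By Theorem \ref{main:kahler}, their restrictions to a submanifold depend only on the induced metric and $2$-form.
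\endproof

\section{Finsler manifolds}\label{sec:finsler}

Finsler metrics are assumed smooth off the zero section, with positively curved unit spheres. The proof below applies whether or not they are required to be reversible.

\proof[Proof of Theorem \ref{main:finsler}]
A Minkowski norm $N$ on $\R^n$ extends to one on $\R^n\times\R^m$. For instance, take a homogeneous regularized maximum of $(N(v)^2+|v'|^2)^{1/2}$ and $(c|v|^2+4|v'|^2)^{1/2}$, with $c>0$ small. This construction is smooth in parameters. So every smooth family of Finsler metrics on $M$ is induced, locally, on the slices of a Finsler manifold $M\times\R^m$.

Let $\phi$ commute with isometric embeddings. As in Step 0 of Lemma \ref{lem:variation}, $\widehat\phi$ is smooth along such families. Its derivative $L(\dot N)$ in the direction of a $1$-homogeneous function $\dot N$ on $TM\setminus0$ is linear and commutes with embeddings. In a chart,
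\[\dot N=\sum_af_a\,(dx^a)^3,\qquad f_a=\frac{\dot N\,dx^a}{\sum_b(dx^b)^4}.\]
Fix $f=f_a$. Extend $N$ and $f$ to $M\times\R^5\times\R^4$, and give each submanifold the restrictions of both. Put
\[\langle a_0,a_1,a_2,a_3\rangle=f\,a_0\,da_1\,da_2\,da_3.\]
This bracket satisfies (a) and is symmetric in its last three arguments.

Steps 1 and 2 of Lemma \ref{lem:variation} take place inside $M\times\R^5\times\R^4$. They require only that the data induced on the graph of $(\epsilon_ia_i)$ depend smoothly on $\epsilon$, which holds here. By Step 3, $L\langle a_0,\dots,a_3\rangle(\Phi)$ is a linear function of the symmetric $3$-tensor $\Phi^*(a_0\,da_1\,da_2\,da_3)$. That tensor is zero, and so $L=0$.

Finsler metrics form a convex set, so $\widehat\phi$ does not depend on the metric. On Riemannian manifolds $\phi$ is a series in $t$. It is unchanged under $g\mapsto4g$, which doubles $t$, so it is a constant $c$. Thus $\phi-c\chi$ is a smooth measure on every Finsler manifold. Each one is locally a hypersurface in another, and therefore $\phi=c\chi$.
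\endproof

\section{Contact manifolds}\label{sec:contact}

Generalized valuations are described by the data of (V3), with distributional coefficients. In particular, a closed Legendrian generalized form on the cosphere bundle, of degree $\dim M$ and with vanishing fiber integral, defines a unique generalized valuation with $C=0$; see \cite{AB} and \cite[Section 3]{Fa}. We define the symbol and the transform by the same formulas as before. By \cite[Theorem 1.1]{Fa}, the generalized valuations on a connected contact manifold $M^{2n+1}$ that are invariant under all contactomorphisms have the basis $\phi_0=\chi,\phi_2,\dots,\phi_{2n}$.

\proof[Proof of Theorem \ref{main:contact}]
\textit{Step 1.} Work in a chart with a contact form $\alpha$, and put $u=\alpha_x(y)$. For $\psi=0$ the components of $\Phi^*\alpha$ are $(\alpha_1,\alpha_2)=(u\theta^2,-u\theta^1)$. So for invertible $u$ they have a unique common zero $\theta_0$, which is found by finitely many iterations. The matrix $m=(\partial_i\alpha_j(\theta_0))$ is invertible. It transforms as a bilinear form under reparametrizations, and it is multiplied by a scalar when $\alpha$ is rescaled. Hence $q=\det(m+m^T)/\det m$ is invariant and depends only on the contact structure. It is a polynomial in $y$, $\psi$ and $u^{-1}$, with coefficients smooth in $x$.

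The symmetric matrix $m+m^T$ has the entries $d\alpha(\partial_i\Phi,\partial_j\Phi)$, taken at $\theta_0$. So the term of lowest order in $\psi$ of $q$ is
\[u^{-2}\det\big(d\alpha(\psi_i',\psi_j')\big),\qquad\psi'_i=\psi_i-\frac{\alpha(\psi_i)}u\,y\in\ker\alpha.\]
By Lemma \ref{lem:symplectic}, for $k\le n$ the power $q^k$ starts with a non-zero term of bidegree $(2k,2k)$.

\textit{Step 2.} The finite part $\pf$ replaces $u^{-j}$ by $\frac12\big((u+i0)^{-j}+(u-i0)^{-j}\big)$. It commutes with derivatives and with multiplication by polynomials, and it does not depend on the choice of $\alpha$. So $\pf q^k$ is a tempered distribution in $y$ whose components have the required homogeneity. It satisfies \eqref{eq:invariance} everywhere, and it transforms by \eqref{eq:chain}.

Inverting the Fourier transform gives $S=\sum_{j\geq2k}S_j$ satisfying \eqref{eq:symbol} and \eqref{eq:change}. Thus $\beta^{-1}S$ defines a global closed Legendrian generalized form on the cosphere bundle. For $k\geq1$ its fiber integral vanishes, since $S_1=0$. We obtain a generalized valuation with the transform $\pf q^k$, invariant under all contactomorphisms.

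\textit{Step 3.} For $1\le k\le n$, the component $S_{2k}$ is non-zero and homogeneous of degree greater than $-\dim M$. It is therefore not supported at $\xi=0$. So these $n$ valuations and $\chi$ are linearly independent. By the theorem of \cite{Fa} quoted above, they form a basis of the span of $\phi_0,\dots,\phi_{2n}$.
\endproof

\end{document}
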